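\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[linesnumbered,ruled,noend]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nz}[1]{\lVert #1\rVert_0}
\newcommand{\din}{{\delta_{\mathrm{in}}}}
\newcommand{\dout}{{\delta_{\mathrm{out}}}}
\newcommand{\mi}{m_{\mathrm{in}}}
\newcommand{\mo}{m_{\mathrm{out}}}
\newcommand{\OSMM}{\mathsf{OSMM}}
\newcommand{\FSMM}{\mathsf{FSMM}}
\DeclareMathOperator{\supp}{supp}
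\DeclareMathOperator{\poly}{poly}

\title{Fully Sparse Matrix Multiplication Below Exponent $4/3$\\ Using Linear Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a faster algorithm for \emph{fully sparse matrix multiplication} ($\FSMM$), in which the two factors have $\mi$ non-zero entries and their product is promised to have at most $\mo$. The algorithm is deterministic, works over every field, and performs $\Ot((\mi+\mo)\cdot\mo^{0.329})$ operations. In terms of $m=\mi+\mo$ this is $\Ot(m^{1.329})$.

The best previous exponent, with or without randomness, was $4/3$. It follows from work of Abboud, Bringmann, Fischer, and K\"unnemann (2024), Bennett, Gajulapalli, Golovnev, and Warton (2025), and Graia (2026), together with the 2026 bounds on rectangular matrix multiplication. Those algorithms would not go below $4/3$ even if $\omega=2$.

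Our main tool is an identity, valid over every ring, for the product of a dense matrix and a sparse matrix. It uses a binary linear code to superimpose many blocks of the sparse factor, and then removes the resulting interference cheaply.
\end{abstract}

\tableofcontents

\section{Introduction}

How fast can two matrices be multiplied when the answer is known to be sparse? In the \emph{output-sparse} problem $\dout$-$\OSMM$, we are given $n\times n$ matrices $A,B$ such that $AB$ has $O(n^{\dout})$ non-zero entries. In the more general \emph{fully sparse} problem $(\din,\dout)$-$\FSMM$, the inputs additionally have $O(n^{\din})$ non-zero entries.

Bennett, Gajulapalli, Golovnev, and Warton~\cite{BGGW25} solved $\dout$-$\OSMM$ deterministically with exponent $\omega(\dout/2,1,1)$, where $\omega(\cdot,\cdot,\cdot)$ denotes the exponent of rectangular matrix multiplication, and they extended this theorem to $\FSMM$. Graia~\cite{Gra26} has since made the deterministic bounds match the randomized bounds of~\cite{ABFK24,BGGW25}. For dense inputs this closes the question: the exponent is $\omega(\max\{\dout-1,0\},1,1)$, and a padding argument rules out anything smaller~\cite[Proposition~4.3]{BGGW25}.

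For sparse inputs, the same padding argument shows only that $\FSMM$ is equivalent to an \emph{input-sparse rectangular} multiplication problem, whose complexity is unknown. The explicit bounds for that problem come from treating some columns na\"ively and the rest as a dense matrix. In this work we give a polynomially faster algorithm for it, and hence for $\FSMM$.

\subsection{Our Work}

We write $\nz{M}$ for the number of non-zero entries of $M$. Our main theorem does not depend on the dimensions of the matrices.

\begin{maintheorem}[Deterministic FSMM]\label{thm:main}
Let $R$ be a field. There is a deterministic algorithm that, given matrices $A,B$ over $R$ with $\nz{A}+\nz{B}\le\mi$ and a positive integer $\mo\ge\nz{AB}$, computes $AB$ using
\[
\Ot\big((\mi+\mo)\cdot\mo^{0.329}\big)
\]
operations.
\end{maintheorem}

In the parameters of~\cite{BGGW25}, we get the following strengthening of their deterministic theorem over fields. The first term of the minimum is Graia's, and the second is new.

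\begin{maintheorem}[Square matrices]\label{thm:square}
Let $R$ be a field, let $\din,\dout\in[0,2]$, and let $\eps>0$. Then $(\din,\dout)$-$\FSMM_R$ can be solved deterministically using $O(n^{\beta+\eps})$ operations, where
\[
\beta:=\min\Big\{\omega(\max\{\dout-1,0\},1,1),\ \ \max\{\din,\dout\}+0.329\,\dout\Big\}\ .
\]
\end{maintheorem}

The case $R=\mathbb{Q}$ covers integer matrices, and therefore Boolean products. Both of our reductions (Theorems~\ref{thm:dense-sparse} and~\ref{thm:reduction}) hold over arbitrary rings. We need a field only to substitute the current bounds on dense multiplication (Theorem~\ref{thm:rect}), which are stated for fields.

\subsection{Applications and Comparison with Prior Work}

Abboud, Bringmann, Fischer, and K\"unnemann~\cite{ABFK24}, improving on~\cite{YZ05,AP09}, showed that when $\mo=\mi^{r}$ the product can be computed in time roughly $\mi^{\sigma}$, where $\sigma$ solves
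\[
\omega(\sigma-1,\ 2-\sigma,\ 1+r-\sigma)=\sigma\ .
\]
They also gave evidence, based on the all-edges triangle problem, that this bound might be optimal. Since $\omega(a,b,c)\ge b+c$, we always have $\sigma\ge1+r/3$, however fast dense multiplication turns out to be. In terms of $m=\mi+\mo$, their bound was $O(m^{1.346})$ when it appeared. After OpenAI's proof that $\omega\le9/4$~\cite{Ope26} and its rectangular extensions~\cite{Uzn26,ABZ26}, we have $\sigma=1+r/3$ for all $r\le1$, and the bound in terms of $m$ is $m^{4/3+o(1)}$.

Theorem~\ref{thm:main} replaces $1+r/3$ by $1+0.329r$ for every $r\in(0,1]$, and $m^{4/3}$ by $m^{1.329}$. To our knowledge this is the first algorithm, randomized or not, with an exponent below $4/3$. For $n\times n$ matrices, Theorem~\ref{thm:square} improves the previous exponent $\din+\dout/3$ throughout the region $0<\dout\le\din\le1+\dout/3$. For example, at $\din=\dout=3/2$ the best earlier running time was $n^{2+o(1)}$, and ours is $O(n^{1.994})$. We claim no improvement for dense inputs, or when the output is much larger than the input.

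Our results are consistent with the optimality statements of~\cite{BGGW25,Gra26}. These express the exponent of $\FSMM$ in terms of $\omega_{\din}(\eta_1,1,\eta_2)$, the exponent of multiplying an $n^{\eta_1}\times n$ matrix by an $n\times n^{\eta_2}$ matrix when both have $O(n^{\din})$ non-zero entries. Theorem~\ref{thm:rectangular} is a new upper bound on that quantity.

The closest work in spirit is that of Alman and Vassilevska Williams~\cite{AV26} (see also~\cite{KL26}). They compute any polynomially sparse set of prescribed entries of an $N\times D$ by $D\times N$ product in truly subquadratic time when $D\le N^{0.12}$. Majdoddin~\cite{Maj26} extended the range to $D\le N^{0.172}$. The bottleneck of $\FSMM$ is a transposed form of their problem at $D=\sqrt N$, outside both ranges. We take from~\cite{AV26} the idea of splitting the work into a few products that are shared by many entries and a small private computation for each entry. Their split comes from recursing on an identity of Sch\"onhage, while ours comes from one application of a different identity. As an application, we compute $N^{3/2}$ prescribed entries at $D=\sqrt N$ with $O(N^{1.994})$ operations (Corollary~\ref{cor:entries}). This does not subsume~\cite{AV26,Maj26}, which allow much denser sets of entries.

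\subsection{Technical Overview}

\paragraph{The bottleneck.}
Suppose that $\mi=\mo=m$. Compressed sensing reduces $\FSMM$ to products of an $x\times y$ matrix $A$ and a $y\times z$ matrix $B$ with $xz\approx m$. Put $N:=m^{2/3}$. In the hardest case for earlier algorithms, $A$ is a dense $\sqrt N\times N$ matrix and $B$ is an $N\times N$ matrix with $N^{3/2}$ non-zero entries. The na\"ive algorithm pays $\sqrt N$ for each of these entries, and a dense algorithm must write out all of $B$. Both cost $N^2=m^{4/3}$.

\paragraph{Superimposing blocks.}
Cut $B$ into blocks indexed by pairs $(i,j)$ of $h$-bit strings. A word $c$ of a linear code $\cC\subseteq\F_2^h$ acts on a pair by exchanging the bits of $i$ and $j$ on the support of $c$. We add up the blocks of $B$ along an orbit, multiply the sum once by the corresponding sum of blocks of $A$, and add the result to all of the corresponding output blocks. This produces the terms that we want, along with two kinds of unwanted terms. In a \emph{cross term}, the block of $A$ and the output block are moved by different codewords $c\ne c'$. In a \emph{diagonal term}, they are moved by the same codeword $c\ne0$.

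\paragraph{Removing the unwanted terms.}
The two indices of a cross term agree on the whole support of $c+c'$. For a good code, only about a $|\cC|(3/4)^h$ fraction of all pairs agree on the support of some non-zero codeword. So the cross terms fit into dense products whose total size is much less than $N^2$.

To handle the diagonal terms, we cut $A$ into $K$ horizontal strips and use a different subcode for each strip, so that each non-zero codeword occurs in few subcodes. Diagonal terms from different strips then mostly belong to different codewords. We can therefore superimpose them too, at the price of more cross terms. What is left is a few na\"ive multiplications in which the left factor has the height of a single strip. This saves a factor of about $K$ for each non-zero entry of $B$.

\paragraph{Paying for the smaller blocks.}
Cutting a dense product into blocks usually makes it more expensive. However, the current bound on $\omega(k,1,1)$ grows only quadratically as $k$ passes $1/2$. With $2^h=N^\tau$, we lose $O(\tau^2)$ in the exponent and gain $\Omega(\tau)$.

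\paragraph{Origins of the ingredients.}
Multiplying sums and then correcting for cheap cross terms goes back to Winograd's inner product trick~\cite{Win68} and Pan's trilinear aggregation~\cite{Pan78}. Alon, Moitra, and Sudakov~\cite{AMS13} exchanged coordinates along a linear code in order to decompose nearly complete graphs into induced matchings, and our orbits are a variant of their matchings. Our subcodes are defined by polynomial evaluation, as in the superimposed codes of Kautz and Singleton~\cite{KS64}. The compressed sensing step is a minor variant of Graia's~\cite{Gra26}. The new parts are the identity in Lemma~\ref{lem:identity} and the algorithms built from it.

\section{Preliminaries}

Logarithms are to base $2$, $[n]:=\{1,\dots,n\}$, and $\Ot(\cdot)$ hides factors that are polylogarithmic in the size of the instance. A vector is \emph{$t$-sparse} if it has at most $t$ non-zero entries, and a matrix is \emph{$t$-column-sparse} if all of its columns are. For $c,c'\in\F_2^h$, we write $\supp(c)$ for the support of $c$, $|c|$ for its size (the weight of $c$), and $c\odot c'$ for the coordinate-wise product.

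Sparse matrices are stored as lists of positions and values. An \emph{operation} is an arithmetic operation or zero test in the ring $R$, or a word operation on indices.

\subsection{Matrix Multiplication}

\begin{definition}[\cite{BGGW25}]
An instance of $(\din,\dout)$-$\FSMM_R$ is a pair $A,B\in R^{n\times n}$ with $\nz{A},\nz{B}=O(n^{\din})$ and $\nz{AB}=O(n^{\dout})$, where the implied constants are fixed. The task is to output $AB$. The case $\din=2$ is called $\dout$-$\OSMM_R$.
\end{definition}

Let $T(x,y,z)$ be the cost of multiplying dense $x\times y$ and $y\times z$ matrices over $R$. This includes reading and writing, so $T(x,y,z)\ge xy+yz+xz$. For a field $R$, let $\omega(a,b,c)$ be the infimum of all $\gamma$ such that $T(\lceil m^a\rceil,\lceil m^b\rceil,\lceil m^c\rceil)=O(m^\gamma)$.

\subsection{Properties of Matrix Multiplication Exponents}

\begin{proposition}[\cite{LR83}]\label{prop:omega}
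The function $\omega(a,b,c)$ is symmetric, convex, and non-decreasing in each argument. Moreover, $\omega(a,b,c+d)\le\omega(a,b,c)+d$ for $d\ge0$.
\end{proposition}

For fixed $\eps>0$, the bound $T(O(m^a),O(m^b),O(m^c))=O(m^{\omega(a,b,c)+\eps})$ holds uniformly over $a,b,c\in[0,1]$, since we can round $a,b,c$ up to a fine finite grid.

\begin{theorem}[{\cite{Uzn26}, \cite[Theorem~1.2]{ABZ26}}]\label{thm:rect}
Over every field, if $0<a\le\min\{b,c\}$ then
\[
\omega(a,b,c)\le b+c+\frac{\max\{a(b+c)-bc,\ 0\}^2}{4abc}\ .
\]
In particular, $\omega(a,b,b)\le 2b+(2a-b)^2/(4a)$ for $0<a\le b$.
\end{theorem}

When $a(b+c)>bc$, the right-hand side equals $(ab+bc+ca)^2/(4abc)$, which is the form given in~\cite{ABZ26}.

\subsection{Input-Sparse Matrix Multiplication}

Multiplying each non-zero entry of $B$ by the matching column of $A$ gives the following standard bound.

\begin{proposition}[\cite{Gus78}]\label{prop:naive}
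If $A$ is $t$-column-sparse, then $\nz{AB}\le t\nz{B}$, and $AB$ can be computed using $\Ot(\nz{A}+t\nz{B})$ operations. The symmetric statement holds if the rows of $B$ are $t$-sparse.
\end{proposition}

\section{Dense-by-Sparse Matrix Multiplication}

Throughout this section $R$ is an arbitrary ring. We construct the code in Section~\ref{sec:code}, prove the identity in Section~\ref{sec:identity}, and turn it into a reduction to dense multiplication in Section~\ref{sec:alg}.

\subsection{Codes Acting on Pairs}\label{sec:code}

\begin{lemma}\label{lem:code}
Let $K,L$ be powers of two with $2\le K\le L\le 2^h$. In deterministic time $2^hL\cdot\poly(h)$ we can construct a linear code $\cC\subseteq\F_2^h$ of size $L$ and linear subcodes $\cC_1,\dots,\cC_K\subseteq\cC$ with the following properties.
\begin{enumerate}
\item For each $w\in[h]$, the number $a_w$ of words of weight $w$ in $\cC$ is at most $hL2^{-h}\binom hw$.
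\item For each $k\in[K]$, we have $|\cC_k|\ge L/K$.
\item Each non-zero word lies in at most $h$ of the subcodes. Hence $\sum_k|\cC_k|\le K+hL\le2hL$.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\F_2^h$ with the field $\F_{2^h}$, and fix an $\F_2$-subspace $V$ of size $L$. If $\gamma$ is a uniformly random non-zero field element, then so is $\gamma v$ for each non-zero $v\in V$. The code $\gamma V$ therefore satisfies
\[
\mathbb{E}\Big[\sum_{w=1}^h a_w\Big/\binom hw\Big]=h\cdot\frac{L-1}{2^h-1}\le hL2^{-h}\ .
\]
We try every $\gamma$ and let $\cC:=\gamma V$ minimize the sum. This gives Item~1.

Next, list the elements of $\F_K$ as $\zeta_1,\dots,\zeta_K$. For $c\in\F_2^h$ let $f_c(Z):=\sum_{p=1}^h c_pZ^{p-1}$, and set $\cC_k:=\{c\in\cC: f_c(\zeta_k)=0\}$. This is the kernel of an $\F_2$-linear map from $\cC$ to $\F_K$, which gives Item~2. Item~3 holds because $f_c$ has fewer than $h$ roots when $c\ne0$.
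\end{proof}

For a pair $e=(i,j)\in\F_2^h\times\F_2^h$ and a word $c\in\F_2^h$, define
\[
i^c:=i+c\odot(i+j),\qquad j^c:=j+c\odot(i+j),\qquad e^c:=(i^c,j^c)\ .
\]
Thus $e^c$ is obtained by exchanging the bits of $i$ and $j$ on $\supp(c)$. Note that $i^c$ and $j^c$ each depend on the whole pair $e$. Since $i^c+j^c=i+j$, we have $(e^c)^{c'}=e^{c+c'}$, so every linear code acts on the set of pairs.

\begin{lemma}\label{lem:swap}
Let $\cC,\cC_1,\dots,\cC_K$ be as in Lemma~\ref{lem:code}.
\begin{enumerate}
\item For every pair $(i,j)$ and all $c,c'\in\cC$, the strings $i^c$ and $j^{c'}$ agree on $\supp(c+c')$.
\item If $L\le(4/3)^h$, then each $\cC_k$ has at most $2hK4^h/L$ orbits on the set of pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
The string $i^c+j^{c'}=(i+j)+(c+c')\odot(i+j)$ vanishes on $\supp(c+c')$, which is Item~1.

A word $c$ fixes $(i,j)$ exactly when $i$ and $j$ agree on $\supp(c)$, so it fixes $4^h2^{-|c|}$ pairs. By the orbit-counting lemma and Lemma~\ref{lem:code}, the number of orbits of $\cC_k$ is
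\[
\frac{4^h}{|\cC_k|}\sum_{c\in\cC_k}2^{-|c|}
\le\frac{K4^h}{L}\Big(1+\sum_{w=1}^ha_w2^{-w}\Big)
\le\frac{K4^h}{L}\big(1+hL(3/4)^h\big)\le\frac{2hK4^h}{L}\ .\qedhere
\]
\end{proof}

\subsection{The Identity}\label{sec:identity}

Let $A\in R^{x\times y}$ and $B\in R^{y\times z}$, where $x':=x/K$, $y':=y/2^h$, and $z':=z/2^h$ are integers. Cut $A$ into blocks $A_{k,i}\in R^{x'\times y'}$ for $k\in[K]$ and $i\in\F_2^h$. Cut $B$ into blocks $B_e\in R^{y'\times z'}$ indexed by pairs $e=(i,j)$. For $M\in R^{x'\times z'}$, let $[M]_{k,j}$ be the $x\times z$ matrix that has $M$ in block $(k,j)$ and zeros elsewhere. For $e=(i,j)$, define the \emph{term}
\[
\Phi_e(k,c;k',c'):=\big[A_{k,i^c}\,B_e\big]_{k',\,j^{c'}}\ .
\]
Ordinary block multiplication says that
\begin{equation}\label{eq:block}
AB=\sum_e\sum_{k=1}^K\Phi_e(k,0;k,0)\ .
\end{equation}

Let $\Pi:=\{(k,c):k\in[K],\ c\in\cC_k\setminus\{0\}\}$. We partition $\Pi$ into classes $\Pi_1,\dots,\Pi_h$ by putting $(k,c)$ in $\Pi_q$ if $\cC_k$ is the $q$th subcode that contains $c$. This is possible by Lemma~\ref{lem:code}, Item~3. No codeword appears twice in one class, so $|\Pi_q|\le L$. Define
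\[
S:=\sum_e\sum_{k=1}^K\ \sum_{c,c'\in\cC_k}\Phi_e(k,c;k,c'),
\qquad
U:=\sum_e\sum_{q=1}^h\ \sum_{(k,c),(k',c')\in\Pi_q}\Phi_e(k,c;k',c')\ .
\]
A term of either sum is a \emph{cross term} if $c\ne c'$. Let $E$ be the sum of the cross terms of $S$ minus the sum of the cross terms of $U$.

\begin{lemma}\label{lem:identity}
$AB=S-U-E$.
\end{lemma}

\begin{proof}
By the definition of $E$, only terms with $c=c'$ remain in $S-U-E$. Fix $e$. The remaining terms of $S$ are $\Phi_e(k,c;k,c)$ for $k\in[K]$ and $c\in\cC_k$. In $U$, the condition $c=c'$ forces $k=k'$, because a codeword appears at most once in each class. So the remaining terms of $U$ are $\Phi_e(k,c;k,c)$ for $(k,c)\in\Pi$, each occurring once. The difference is $\sum_k\Phi_e(k,0;k,0)$, and \eqref{eq:block} completes the proof.
\end{proof}

\subsection{The Reduction and its Analysis}\label{sec:alg}

Algorithm~\ref{alg:dense-sparse} evaluates $S$ and $E$ by dense products, and $U$ by na\"ive ones. For $E$ we need some more notation. Consider a non-zero word $g\in\cC$ of weight $w$ and a string $v\in\F_2^{\supp(g)}$. Let
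\[
I_{g,v}:=[K]\times\{i\in\F_2^h: i\text{ equals }v\text{ on }\supp(g)\}\ ,
\]
which has $K2^{h-w}$ elements. We \emph{assign} the cross term $\Phi_e(k,c;k',c')$ to $(g,v)$, where $g:=c+c'$ and $v$ is the restriction of $i^c$ to $\supp(g)$. By Lemma~\ref{lem:swap}, Item~1, both $(k,i^c)$ and $(k',j^{c'})$ then lie in $I_{g,v}$.

Let $A^{g,v}$ be the $x'\times Ky/2^w$ matrix formed by placing the blocks $A_{k,i}$ with $(k,i)\in I_{g,v}$ side by side. Let $B^{g,v}$ be the following $Ky/2^w\times Kz/2^w$ matrix, whose blocks are indexed by $I_{g,v}\times I_{g,v}$. Start from zero, and for every cross term $\Phi_e(k,c;k',c')$ assigned to $(g,v)$, add $\pm B_e$ to block $((k,i^c),(k',j^{c'}))$. The sign is $+$ for terms of $S$ and $-$ for terms of $U$.

\begin{algorithm}[th]
\DontPrintSemicolon
\KwIn{$A\in R^{x\times y}$, a sparse matrix $B\in R^{y\times z}$, and parameters $h,K,L$.}
\KwOut{$AB$.}
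Construct $\cC,\cC_1,\dots,\cC_K$ and $\Pi_1,\dots,\Pi_h$, and set $S,U,E:=0\in R^{x\times z}$.\;
\For{each $k\in[K]$ and each orbit $\cO$ of $\cC_k$, with a representative $(i,j)$}{
  Compute $M:=\big(\sum_{c\in\cC_k}A_{k,i^c}\big)\big(\sum_{e\in\cO}B_e\big)$ by dense multiplication.\;
  For each $c'\in\cC_k$, add $M$ to block $(k,j^{c'})$ of $S$.\;
}
\For{each pair $e=(i,j)$ and each $q\in[h]$}{
  Compute $M:=\big(\sum_{(k,c)\in\Pi_q}A_{k,i^c}\big)B_e$ by na\"ive sparse multiplication.\;
  For each $(k',c')\in\Pi_q$, add $M$ to block $(k',j^{c'})$ of $U$.\;
}
Build all of the matrices $A^{g,v}$ and $B^{g,v}$.\;
\For{each non-zero $g\in\cC$ and each $v\in\F_2^{\supp(g)}$}{
  Compute $M:=A^{g,v}B^{g,v}$ by dense multiplication.\;
  For each $(k,j)\in I_{g,v}$, add the block of $M$ indexed by $(k,j)$ to block $(k,j)$ of $E$.\;
}
\KwRet $S-U-E$.
\caption{Dense-by-sparse matrix multiplication over a ring $R$.}
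\label{alg:dense-sparse}
\end{algorithm}

\begin{theorem}\label{thm:dense-sparse}
Let $K,L$ be powers of two with $2\le K\le L\le(4/3)^h$. Suppose that $K$ divides $x$ and that $2^h$ divides $y$ and $z$. Then Algorithm~\ref{alg:dense-sparse} outputs $AB$ using $\Ot(T_1+T_2+T_3+T_4)$ operations, where
\begin{align*}
T_1&:=\Big(\frac xK+L^2\Big)\nz{B},
&T_2&:=2^hL\cdot\frac xK\cdot(y+z),\\
T_3&:=\frac{K^24^h}{L}\cdot T\Big(\frac xK,\frac y{2^h},\frac z{2^h}\Big),
&T_4&:=\sum_{w=1}^hL\binom hw2^{w-h}\cdot T\Big(\frac xK,\frac{Ky}{2^w},\frac{Kz}{2^w}\Big)\ .
\end{align*}
\end{theorem}

\begin{proof}
We first show that the three loops compute $S$, $U$, and $E$. Replacing a pair $(i,j)$ by another pair in its $\cC_k$-orbit only permutes the lists $(i^c)_{c\in\cC_k}$ and $(j^{c'})_{c'\in\cC_k}$. Hence, for any representative $(i,j)$ of an orbit $\cO$,
\[
\sum_{e\in\cO}\ \sum_{c,c'\in\cC_k}\Phi_e(k,c;k,c')
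=\sum_{c'\in\cC_k}\Big[\Big(\sum_{c\in\cC_k}A_{k,i^c}\Big)\Big(\sum_{e\in\cO}B_e\Big)\Big]_{k,\,j^{c'}}\ .
\]
The lists are taken with multiplicity, so this also holds when $|\cO|<|\cC_k|$. Thus the first loop computes $S$. The second loop computes $U$ by distributivity. In the third loop, a summand $\pm B_e$ in block $((k,i^c),(k',j^{c'}))$ of $B^{g,v}$ contributes exactly $\pm\Phi_e(k,c;k',c')$, so this loop computes $E$. The output is correct by Lemma~\ref{lem:identity}.

We now count operations. We suppress factors of $\poly(h)$, as we may since $h\le\log y$. Constructing the codes and listing all orbits takes $\Ot(4^hL)$ operations, and $4^hL\le T_2$.

By Lemma~\ref{lem:swap}, Item~2, the first loop has at most $2hK^24^h/L$ iterations. Its dense products, including the initialization of their arrays, therefore cost $\Ot(T_3)$. Adding up the blocks of $B$ takes $K\nz{B}\le T_1$ additions in total. Adding up the blocks of $A$ and distributing the results takes at most
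\[
\frac{2hK4^h}{L}\sum_k|\cC_k|\cdot x'(y'+z')\le4h^2\cdot2^hK\,x'(y+z)=\Ot(T_2)
\]
additions.

An iteration of the second loop costs $O(x'\nz{B_e}+Lx'(y'+z'))$. Summing over the $4^h$ pairs and the $h$ classes gives $\Ot(T_1+T_2)$.

Finally, the number of choices of $(g,v)$ with $|g|=w$ is $a_w2^w\le hL\binom hw2^{w-h}$. Copying the matrices $A^{g,v}$, initializing the matrices $B^{g,v}$ to zero, and running the third loop therefore cost $\Ot(T_4)$. To fill in the matrices $B^{g,v}$, we go through the cross terms of each pair $e$ with $B_e\ne0$. Each pair has at most $\sum_k|\cC_k|^2+\sum_q|\Pi_q|^2\le3hL^2$ cross terms, and each of these takes $\nz{B_e}$ additions. The total is $\Ot(L^2\nz{B})=\Ot(T_1)$.
\end{proof}

\section{Fully Sparse Matrix Multiplication}

In Section~\ref{sec:rectangular} we instantiate Theorem~\ref{thm:dense-sparse} to get our bound for input-sparse rectangular products. In Section~\ref{sec:cs} we reduce $\FSMM$ to such products, and in Section~\ref{sec:main} we deduce the main theorems.

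\subsection{Input-Sparse Rectangular Products}\label{sec:rectangular}

\begin{theorem}\label{thm:rectangular}
Let $R$ be a field, and let $A\in R^{x\times y}$ and $B\in R^{y\times z}$ satisfy $xz\le m$ and $\nz{A}+\nz{B}\le m_0$. Then $AB$ can be computed deterministically using $\Ot((m_0+m)\cdot m^{0.3289})$ operations.
\end{theorem}

\begin{proof}
\emph{Normalization.} A column of $A$ and the matching row of $B$ together have at most $x+z\le2m$ non-zero entries. We can therefore split the inner indices greedily into $O(1+m_0/m)$ groups with at most $3m$ non-zero entries each. Adding up the products of the groups costs $O(m)$ per group. After replacing $m$ by $3m$, it thus suffices to prove the bound $\Ot(m^{1.3289})$ when $m_0\le m$.

By transposing if necessary, assume that $x\le z$. By increasing $m$ by a constant factor and padding with zeros, we may also assume that $m=16^h$ for a sufficiently large integer $h$, that $x\le\sqrt m$ is a power of two, and that $z=m/x$.

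Let $X$ be the largest power of two that is at most $m^{0.3289}$, and let $Y:=m/X=\Theta(m^{0.6711})$. As in~\cite{YZ05,ABFK24}, we first deal with the $X$-sparse columns of $A$ using Proposition~\ref{prop:naive}. This costs $\Ot(Xm)=\Ot(m^{1.3289})$. If $x\le X$ we are done. Otherwise at most $Y$ columns remain, and we pad so that $y=Y$. Put $K:=x/X\ge2$, so that $z=Y/K$, and write $K=m^\kappa$. In the rest of the proof we omit a factor of $O(m^{\eps})$, with $\eps=10^{-5}$, from the cost of each dense product.

\medskip\noindent\emph{Case 1: $\kappa>0.0137$.} Here $x=\Theta(m^\xi)$ for some $\xi\in[0.3426,0.5]$, and we use one dense product. Its exponent $\omega(\xi,0.6711,1-\xi)$ is convex in $\xi$, so it is enough to check the endpoints. By Theorem~\ref{thm:rect},
\begin{align*}
\omega(0.3426,\,0.6711,\,0.6574)&\le1.3285+0.014^2/0.6<1.32883,\\
\omega(0.5,\,0.6711,\,0.5)&\le1.1711+0.25^2/0.6711<1.27\ .
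\end{align*}

\medskip\noindent\emph{Case 2: $\kappa\le0.0137$.} We run Algorithm~\ref{alg:dense-sparse}, taking $L$ to be the largest power of two that is at most $m^{0.0725}$. We have
\begin{equation}\label{eq:h}
2^h=m^{1/4}\qquad\text{and}\qquad(4/3)^h=m^{\log(4/3)/4}\ge m^{0.1037},
\end{equation}
so the hypotheses of Theorem~\ref{thm:dense-sparse} hold. Its first two terms are
\[
T_1\le(X+L^2)m=O(m^{1.3289})\qquad\text{and}\qquad T_2\le2^hLX\cdot2Y\le2m^{1.3225}\ .
\]

The exponent of $T_3$ is $2\kappa+0.5-0.0725+\omega(0.3289,\,0.4211,\,0.4211-\kappa)$. By Proposition~\ref{prop:omega} this is largest at $\kappa=0.0137$. There, Theorem~\ref{thm:rect} bounds it by
\[
0.4549+\omega(0.3289,\,0.4211,\,0.4074)\le0.4549+0.8285+0.101^2/0.2256<1.3287\ .
\]

It remains to bound $T_4$. Fix $w\in[h]$ and write $2^w=m^\nu$, so that $\nu=w/(4h)\le1/4$. The dense product in the $w$th summand has dimensions $X$, $KY/2^w$, and $Y/2^w$. By Proposition~\ref{prop:omega} and the last claim of Theorem~\ref{thm:rect}, its exponent is at most
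\[
0.0137+\omega(0.3289,\,0.6711-\nu,\,0.6711-\nu)\le1.3559-2\nu+\frac{(\nu-0.0133)^2}{1.3156}\ .
\]
Since $m^{-2\nu}=4^{-w}$, the $w$th summand is at most
\begin{equation}\label{eq:summand}
m^{0.0725+1.3559}\cdot\binom hw2^{-w-h}\cdot m^{(\nu-0.0133)^2/1.3156}\ .
\end{equation}
Let $u:=\nu-1/12$, so that $w-h/3=4hu$. Hoeffding's inequality, \eqref{eq:h}, and the bound $32/\ln16>11$ give
\[
\binom hw2^{-w-h}=\Big(\frac34\Big)^h\binom hw\Big(\frac13\Big)^w\Big(\frac23\Big)^{h-w}
\le\Big(\frac34\Big)^h\exp(-32hu^2)\le m^{-0.1037-11u^2}\ .
\]
Next, $\nu-0.0133=u+\rho$ for $\rho:=1/12-0.0133<0.0701$. By the Cauchy--Schwarz inequality,
\[
(u+\rho)^2\le\Big(\frac1{11}+1.22\Big)\Big(11u^2+\frac{\rho^2}{1.22}\Big)\le1.3156\,(11u^2+0.0041)\ .
\]
When we substitute both bounds into \eqref{eq:summand}, the terms $11u^2$ cancel. The exponent of each of the $h$ summands is thus at most
\[
0.0725+1.3559-0.1037+0.0041=1.3288\ .
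\]

In both cases, the exponents that come from dense products stay below $1.3289$ after adding~$\eps$.
\end{proof}

The application to prescribed entries follows by transposing the computation.

\begin{corollary}\label{cor:entries}
Let $R$ be a field, let $P\in R^{N\times D}$ and $Q\in R^{D\times N}$ with $D\le\sqrt N$, and let $W\subseteq[N]^2$ have size at most $N^{3/2}$. Then the entries $(PQ)_{i,j}$ for $(i,j)\in W$ can be computed deterministically using $O(N^{1.994})$ operations.
\end{corollary}

\begin{proof}
Let $B$ be the $N\times N$ matrix with an indeterminate at each position of $W$ and zeros elsewhere. Apply Theorem~\ref{thm:rectangular} to $P^TB$ with $m_0,m=O(N^{3/2})$, listing every position of $P^T$ as non-zero. The arithmetic operations of that algorithm depend only on the listed positions. So in time $\Ot(N^{1.5\cdot1.3289})=O(N^{1.994})$ we obtain a straight-line program for
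\[
\sum_{k,j}Q_{k,j}\,(P^TB)_{k,j}=\sum_{(i,j)\in W}B_{i,j}\,(PQ)_{i,j}\ .
\]
The desired entries are the partial derivatives with respect to the $B_{i,j}$. The Baur--Strassen transformation~\cite{BS83} computes all of them with constant overhead.
\end{proof}

\subsection{Reducing FSMM to Rectangular Products via Compressed Sensing}\label{sec:cs}

We use the following compressed sensing scheme, which combines~\cite{BGIKS08} and~\cite{GUV09}.

\begin{theorem}[{\cite[Theorem~3.2]{BGGW25}}]\label{thm:cs}
Fix a ring $R$ and a constant $\alpha>0$. Given $1\le t\le n$, one can construct in deterministic time $\Ot(n)$ a binary, $\poly(\log n)$-column-sparse matrix $H_t$ with $n$ columns and $t^{1+\alpha}\poly(\log n)$ rows. There is a deterministic algorithm $\cR_t$ that uses $t^{1+\alpha}\poly(\log n)$ operations and satisfies $\cR_t(H_t\vec v)=\vec v$ for every $t$-sparse $\vec v\in R^n$.
\end{theorem}

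For $t>n$ we set $H_t:=H_n$ and $\cR_t:=\cR_n$. We may assume that $\cR_t$ returns a $t$-sparse vector within its time bound on \emph{every} input, since we can stop it and return $\vec0$ otherwise.

Algorithm~\ref{alg:fsmm} is Graia's nested recovery~\cite{Gra26}, except that it decodes each column afresh instead of decoding a correction to it. We include the short analysis because we need a bound in terms of $\mi$ and $\mo$ alone.

\begin{algorithm}[th]
\DontPrintSemicolon
\KwIn{$A,B\in R^{n\times n}$, and a power of two $s\ge\nz{AB}$.}
\KwOut{$C=AB$.}
Set $C'=(\vec c\,'_1,\dots,\vec c\,'_n):=0$.\;
\For{$t=1,2,4,\dots,s$}{
  Set $H:=H_t$ and $G:=H_{2s/t}$.\;
  Compute $(HA)(BG^T)-HC'G^T$, and apply $\cR_{2s/t}$ to each of its rows to get a matrix $F$.\;
  For each non-zero column $\vec f_j$ of $F$, set $\vec c\,'_j:=\cR_t(\vec f_j+H\vec c\,'_j)$.\;
}
\KwRet $C'$.
\caption{Deterministic fully sparse matrix multiplication over a ring $R$.}
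\label{alg:fsmm}
\end{algorithm}

\begin{theorem}[after~\cite{Gra26}]\label{thm:reduction}
Let $R$ be a ring and let $\nz{A}+\nz{B}\le\mi$. Then Algorithm~\ref{alg:fsmm} outputs $AB$. Each round multiplies an $x\times n$ matrix by an $n\times z$ matrix, where $xz=\Ot(s^{1+\alpha})$ and both factors have $\Ot(\mi)$ non-zero entries. The rest of the round takes $\Ot(n+\mi+s^{1+\alpha})$ operations.
\end{theorem}

\begin{proof}
Let $\vec c_1,\dots,\vec c_n$ be the columns of $C$. We claim that at the start of round $t$, the matrix $C'$ is $(t/2)$-column-sparse, and $\vec c\,'_j=\vec c_j$ whenever $\vec c_j$ is $(t/2)$-sparse. This is clear for $t=1$.

Suppose that the claim holds for $t$. Then $C-C'$ has at most $2s/t$ non-zero columns, so each row of $H(C-C')$ is $(2s/t)$-sparse. The algorithm decodes the rows of $H(C-C')G^T$. Since the entries of $G$ are $0$ and $1$, they commute with all of $R$, and so $F=H(C-C')$.

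Now let $\vec c_j$ be $t$-sparse. If $\vec f_j\ne\vec0$, then $\vec c\,'_j$ is set to $\cR_t(H\vec c_j)=\vec c_j$. If $\vec f_j=\vec0$, then $\vec c_j$ and $\vec c\,'_j$ are $t$-sparse vectors with the same image under $H$, so they are already equal. All columns of $C'$ are $t$-sparse after the round. This proves the claim for $2t$. Every column of $C$ is $s$-sparse, so $C'=C$ after the last round.

We turn to the cost. The matrices $H$ and $G$ have $x=\Ot(t^{1+\alpha})$ and $z=\Ot((s/t)^{1+\alpha})$ rows, respectively. At the start of the round, $\nz{C'}\le s+(2s/t)(t/2)=2s$. By Proposition~\ref{prop:naive}, computing $HA$ and $BG^T$ takes $\Ot(\mi+n)$ operations and leaves $\Ot(\mi)$ non-zero entries, and computing $HC'G^T$ takes $\Ot(s+n)$ operations. The $x$ calls to $\cR_{2s/t}$ and the at most $2s/t$ calls to $\cR_t$ together take $\Ot(s^{1+\alpha})$ operations.
\end{proof}

\subsection{Deterministic FSMM}\label{sec:main}

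\begin{proof}[Proof of Theorem~\ref{thm:main}]
Delete the zero rows of $A$, the zero columns of $B$, and the unused inner indices. After relabeling and padding, both matrices are $n\times n$ with $n\le\mi$. Let $s$ be the smallest power of two that is at least $\mo$. We run Algorithm~\ref{alg:fsmm} with $\alpha:=10^{-5}$, and compute each product $(HA)(BG^T)$ using Theorem~\ref{thm:rectangular}. By Theorem~\ref{thm:reduction}, the $O(\log(2s))$ rounds take
\[
\Ot\big((\mi+s^{1+\alpha})\cdot s^{0.3289(1+\alpha)}\big)
\]
operations in total. The theorem follows because $0.3289(1+\alpha)<0.329$ and $1.3289(1+\alpha)<1.329$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
If the first term of $\beta$ is the smaller one, use~\cite[Corollary~1.2]{Gra26}, which solves $\dout$-$\OSMM_R$ deterministically with that exponent. Otherwise, apply Theorem~\ref{thm:main} with $\mi=O(n^{\din})$ and $\mo=O(n^{\dout})$.
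\end{proof}

\begin{thebibliography}{BGIKS08}

\bibitem[ABFK24]{ABFK24}
A.~Abboud, K.~Bringmann, N.~Fischer, and M.~K\"unnemann.
The time complexity of fully sparse matrix multiplication.
In \emph{SODA}, pages 4670--4703, 2024.

\bibitem[ABZ26]{ABZ26}
A.~Amanov, M.~van den Berg, and J.~Zuiddam.
Multiplying matrices via polynomials: exposition and barriers.
arXiv:2610.30054, 2026.

\bibitem[AMS13]{AMS13}
N.~Alon, A.~Moitra, and B.~Sudakov.
Nearly complete graphs decomposable into large induced matchings and their applications.
\emph{J. Eur. Math. Soc.}, 15:1575--1596, 2013.

\bibitem[AP09]{AP09}
R.~R. Amossen and R.~Pagh.
Faster join-projects and sparse matrix multiplications.
In \emph{ICDT}, 2009.

\bibitem[AV26]{AV26}
J.~Alman and V.~Vassilevska Williams.
Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs.
arXiv:2610.06783, 2026.

\bibitem[BGGW25]{BGGW25}
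H.~Bennett, K.~Gajulapalli, A.~Golovnev, and E.~Warton.
Output-sparse matrix multiplication using compressed sensing.
arXiv:2508.10250, 2025.

\bibitem[BGIKS08]{BGIKS08}
R.~Berinde, A.~C. Gilbert, P.~Indyk, H.~Karloff, and M.~J. Strauss.
Combining geometry and combinatorics: A unified approach to sparse signal recovery.
In \emph{Allerton}, 2008.

\bibitem[BS83]{BS83}
W.~Baur and V.~Strassen.
The complexity of partial derivatives.
\emph{Theor. Comput. Sci.}, 22:317--330, 1983.

\bibitem[Gra26]{Gra26}
O.~Graia.
Optimal deterministic fully sparse matrix multiplication.
arXiv:2608.18496, 2026.

\bibitem[Gus78]{Gus78}
F.~G. Gustavson.
Two fast algorithms for sparse matrices: Multiplication and permuted transposition.
\emph{ACM Trans. Math. Softw.}, 4(3):250--269, 1978.

\bibitem[GUV09]{GUV09}
V.~Guruswami, C.~Umans, and S.~Vadhan.
Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes.
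\emph{J. ACM}, 56(4), 2009.

\bibitem[KL26]{KL26}
S.~R. Karingula and S.~Lovett.
A simplified proof of polynomial improvements for 3SUM and APSP.
arXiv:2610.15663, 2026.

\bibitem[KS64]{KS64}
W.~H. Kautz and R.~C. Singleton.
Nonrandom binary superimposed codes.
\emph{IEEE Trans. Inf. Theory}, 10(4):363--377, 1964.

\bibitem[LR83]{LR83}
G.~Lotti and F.~Romani.
On the asymptotic complexity of rectangular matrix multiplication.
\emph{Theor. Comput. Sci.}, 23:171--185, 1983.

\bibitem[Maj26]{Maj26}
R.~Majdoddin.
Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems.
arXiv:2610.17420, 2026.

\bibitem[Ope26]{Ope26}
OpenAI.
An upper bound of $9/4$ for the matrix multiplication exponent.
Preprint, \texttt{github.com/openai/math}, October 2026.

\bibitem[Pan78]{Pan78}
V.~Ya. Pan.
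Strassen's algorithm is not optimal: Trilinear technique of aggregating, uniting and canceling for constructing fast algorithms for matrix operations.
In \emph{FOCS}, 1978.

\bibitem[Uzn26]{Uzn26}
P.~Uzna\'nski.
Rectangular matrix multiplication from polynomial products.
arXiv:2610.10494, 2026.

\bibitem[Win68]{Win68}
S.~Winograd.
A new algorithm for inner product.
\emph{IEEE Trans. Comput.}, C-17(7):693--694, 1968.

\bibitem[YZ05]{YZ05}
R.~Yuster and U.~Zwick.
Fast sparse matrix multiplication.
\emph{ACM Trans. Algorithms}, 1(1):2--13, 2005.

\end{thebibliography}
\end{document}
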